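# The G-closure problem is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finitely many rational three-dimensional conductivities, all arbitrarily close to the identity, for which no algorithm decides whether a given rational tensor is attainable by a composite with given rational volume fractions. From dimension five on, the same holds with the volume fractions left free. These G-closures are not semialgebraic, nor definable in any o-minimal structure.

## 1. Introduction

Let $\sigma_1,\dots,\sigma_N$ be symmetric positive definite $n\times n$ matrices, the *phases*. A measurable map $\chi:\mathbb T^n\to\{1,\dots,N\}$ has volume fractions $\theta_j=|\{\chi=j\}|$ and an effective tensor $\sigma^*$ defined by
$$E\cdot\sigma^*E=\min_{u\in H^1(\mathbb T^n)}\int (E+\nabla u)\cdot\sigma_{\chi}(E+\nabla u).$$
Let $\mathbf G$ be the closure of the set of all pairs $(\theta,\sigma^*)$. Its sections $G_\theta$ and their union $G$ are the G-closures with and without prescribed volume fractions. The *G-closure problem* asks for a description of these sets.

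These sets govern optimal control in the leading coefficient of an elliptic equation. Li and Lou [14] state their Cesari-type existence condition in terms of them, and note that precise knowledge of them is lacking in most cases.

**Previous results.**

- For two isotropic phases, $\mathbf G$ is given by explicit algebraic inequalities (Murat and Tartar [25], Lurie and Cherkaev [15]). For two anisotropic planar phases, laminates of bounded rank suffice (Grabovsky [11], Bogdan [4]).
- For three isotropic phases, sharp bounds are known in certain regimes (Nesi [22], Cherkaev [6]). See [7] for recent conditional results in space.
- For arbitrary phases there are local representation theorems [23, 14] and a variational characterization (Francfort and Milton [10]). These involve infinite-dimensional problems.
- The known negative results say that laminates do not always suffice. Milton [19, §31.9] showed this for elasticity, using Šverák's example [24]. For coupled planar fields see [4] and the work of Cao cited there.
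- Several related convex hulls have recently been proved semialgebraic [17, 3].

These results leave open whether the general problem has an explicit solution. We show that it does not.

**Theorem.** *Let $\varepsilon>0$.*

**(a)** *For every $n\ge3$ there are finitely many rational phases with $|\sigma_j-I|<\varepsilon$ such that the set of rational pairs $(\theta,\sigma)$ with $\sigma\in G_\theta$ is not recursively enumerable.*

**(b)** *For every $n\ge5$ there are finitely many rational phases with $|\sigma_j-I|<\varepsilon$ such that the set of rational $\sigma\in G$ is not recursively enumerable.*

*In particular, membership is undecidable. Moreover, the sets $\mathbf G$ in (a) and $G$ in (b) are not definable in any o-minimal expansion of the real field.*

By the last assertion and [8], these sets cannot be described by finitely many inequalities built from algebraic functions, exponentials and logarithms. This remains so if one allows arbitrary real constants and optimization over finitely many auxiliary parameters.

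The theorem concerns exact membership, not approximation. It does not cover $n=2$, isotropic phases, or (b) for $n=3,4$.

**Method.** We draw a counter machine as a system of segments in the space of diagonal $3\times3$ matrices. Equality in a Wiener bound and in one Jensen inequality forces every microstructure to behave like a laminate along these segments. The counters are stored in one further component of the effective resistivity.

Several ingredients have precedents. Our cycles of segments generalize the four-point configuration of [26]. Proposition 4(i) is a version of Müller's theorem [21, 13]; we prove it with space-time martingales, as used for singular integrals in [2]. Interpolation of separately convex functions from a grid appears in [16]. Checking guessed zero tests on side branches is a standard device for timed games [5].

## 2. Standard facts

**(F1)** If $(\theta,\sigma)\in\mathbf G$, then $\sigma\le\sum\theta_j\sigma_j$ and $\sigma^{-1}\le\sum\theta_j\sigma_j^{-1}$ (the Wiener bounds).

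**(F2)** $\mathbf G$ is stable under lamination [1, 23]. Changing a uniformly elliptic coefficient on a set of measure $m$ changes $\sigma^*$ by at most $Cm^\alpha$, where $\alpha>0$. This follows from Meyers' estimate [18].

A *periodic gradient field* is a constant matrix plus the gradient of a periodic $H^1$ map. A *homogeneous gradient Young measure* is a weak limit of the laws of an $L^2$-bounded sequence of such fields. We use the following facts [12, 9].

**(F3)** The generating sequence can be chosen with equi-integrable squares. Hence $2\times2$ minors commute with integration against such a measure. Also, the class is closed under weak limits with bounded second moments.

**(F4)** If gradients bounded in $L^2_{\rm loc}$ generate a Young measure $(\nu_x)$, then almost every $\nu_x$ is a homogeneous gradient Young measure, and the barycentres form a gradient field.

A function on $\mathbb R^3$ is *separately convex* if it is convex in each coordinate.

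## 3. Networks

Fix multiplicatively independent rationals $p,q\in(0,1)$. A *network* is a finite directed graph whose edges, called *wires*, carry labels in $\{1,p^{\pm1},q^{\pm1}\}$. Its nodes are of the following types.

- AND and OR nodes have one incoming and two outgoing wires. The *root* $o$ is an AND node without an incoming wire.
- *Relays* have one or two incoming wires and one outgoing wire.
- The *sink* has one incoming wire and no outgoing wire.

A *derivation* is a possibly infinite rooted tree of pairs (node, argument $\lambda>0$). From an AND node it follows both wires. From an OR node or a relay it follows one. Along a wire the argument is multiplied by the label. The sink may occur only with argument $1$, and the arguments in the tree must be **bounded**.

Fix a two-counter machine with initial state $Q_0$ for which
$$\mathcal S=\{m\in\mathbb N:\text{ the machine never halts when started with counters }(m,0)\}$$
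is not recursively enumerable [20, Ch. 14]. We describe a network by rules. The predicate $\mathrm{One}$ leads to the sink, and
$$\mathrm{Pos}(\lambda)\leftarrow \mathrm{One}(\lambda)\vee\mathrm{Pos}(\lambda/p)\vee\mathrm{Pos}(\lambda/q),$$
$$Z_1(\lambda)\leftarrow\mathrm{One}(\lambda)\vee Z_1(\lambda/q),\qquad Z_2(\lambda)\leftarrow\mathrm{One}(\lambda)\vee Z_2(\lambda/p).$$
Each machine state $Q$ has one of the rules
$$\begin{aligned}
&\text{increment:}&&Q(\lambda)\leftarrow Q'(p\lambda),\\
&\text{test and decrement:}&&Q(\lambda)\leftarrow[Z_1(\lambda)\wedge Q'(\lambda)]\vee[\mathrm{Pos}(\lambda/p)\wedge Q''(\lambda/p)],\\
&\text{halt:}&&Q(\lambda)\leftarrow Q(\lambda/p).
\end{aligned}$$
For the second counter, replace $p,Z_1$ by $q,Z_2$. Call all these predicates *basic*. Finally, put
$$\mathrm{Hub}(\lambda)\leftarrow\bigvee_{\mu\in\{p^{\pm1},q^{\pm1}\}}\mathrm{Hub}(\mu\lambda)\ \vee\bigvee_{P\text{ basic}}P(\lambda),\qquad \mathrm{Root}(\lambda)\leftarrow\mathrm{Hub}(\lambda)\wedge Q_0(\lambda).$$
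The hub serves only to obtain rational volume fractions. To get a network, use binary connectives and collect the occurrences of each predicate by relays.

Put $\mathcal X=\{p^aq^b:a,b\in\mathbb Z_{\ge0}\}$.

**Lemma 1.** *$\mathrm{Root}(p^m)$ is derivable if and only if $m\in\mathcal S$. In that case it has a derivation with all arguments in $\mathcal X$.*

*Proof.* By boundedness, derivations of $\mathrm{Pos},Z_1,Z_2$ are finite, and a halting state has none. So for integers $a,b$, $\mathrm{Pos}(p^aq^b)$ is derivable exactly when $a,b\ge0$. Similarly $Z_1(p^aq^b)$ is derivable exactly when $a=0\le b$, and symmetrically for $Z_2$.

A derivation of $Q(p^aq^b)$ with $a,b\ge0$ must therefore follow the run of the machine from $(Q,a,b)$. It exists exactly when that run is infinite. Finally, $\mathrm{Hub}(p^m)$ is derivable through $\mathrm{Pos}$. ∎

## 4. A separately convex function adapted to the network

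A *drawing* represents the nodes by points of $\mathbb Z^3$, and the wires by otherwise disjoint directed lattice paths with unit steps. All lattice points on these paths are *vertices*. The outgoing steps will be $\pm e_1$ at an AND vertex and $e_1,e_2$ at an OR vertex.

A vertex is *$k$-open* if it has an outgoing step $\pm e_k$. Lattice points that are not vertices are not open in any direction.

A *corner* is a directed path $u\to u+t\to u+t+s$ whose middle vertex is not an AND vertex. If $t=\pm e_i$, its *anchor* is the pair $(u-s,i)$. We write $\Delta_k$ for the centred second difference in direction $k$.

Denote steps by the letters $1,2,3,\bar1,\bar2,\bar3$, where a bar means a minus sign. A *helix* is a path that repeats a three-letter word using each axis once.

**Lemma 2.** *There are a drawing, in which every wire contains a stretch of helix as long as we please, and a function $\hat g:\mathbb Z^3\to\mathbb Q$ such that:*

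**(D1)** *Vertices at distance one are joined by a step and are not open in a common direction.*

**(D2)** *Different corners have different anchors.*

**(D3)** *$\Delta_1\hat g=0$ at AND vertices. All other values $\Delta_k\hat g(u)$ are positive.*

**(D4)** *For each corner with $t=\pm e_i$ and $s=\pm e_k$, we have $\Delta_i\hat g(u-s)>\Delta_k\hat g(u+t)$.*

*Proof.* **Pieces.** We use the following pieces, centred at the origin.

| Piece | Incoming | Outgoing | Nondecreasing coordinates |
|---|---|---|---|
| AND | $(132)^\infty$ | $(123)^\infty,\ (\bar132)^\infty$ | 2, 3 |
| OR | $(123)^\infty$ | $(13\bar2)^\infty,\ 2(321)^\infty$ | 1, 3 |
| relay | $(123)^\infty,\ (12\bar3)^\infty$ | $(123)^\infty$ | 1, 2 |
| bend | $(123)^\infty$ | $(\bar123)^\infty$ | 2, 3 |

Deleting branches gives the root, the sink and the relay with one input. Bends may be transformed by any symmetry of the cube.

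Property (D1) is checked directly from the words. For (D2) we list the anchors, writing $i$ as a subscript. Dots mean that the last three entries repeat, moving away from the origin with the period of the helix.

- The helix $(123)^\infty$ has anchors $(0,-1,0)_1,(1,0,-1)_2,(0,1,0)_3$ and their translates by $\mathbb Z(1,1,1)$.
- AND, incoming: $(0,-2,-1)_3,(-1,-1,-2)_1,(-2,-2,-1)_2,\dots$
- AND, second outgoing: $(0,0,-1)_1,(-1,-1,0)_3,(0,0,1)_2,\dots$
- OR, the two corners centred at the origin: $(-1,0,-1)_3,(0,-1,-1)_3$.
- OR, first outgoing: $(0,0,-1)_1,(1,1,0)_3,(0,0,1)_2,\dots$
- OR, second outgoing: $(0,0,-1)_2,(0,0,0)_3,(-1,1,1)_2,(0,2,0)_1,\dots$
- Relay, second incoming: $(-1,0,1)_3,(0,-1,2)_2,(-1,-2,1)_1,\dots$
- Bend, from the corner centred at the origin on: $(1,0,-1)_3,(0,-1,0)_1,(-1,0,-1)_2,(0,1,0)_3,\dots$

No anchor repeats within a piece.

One more piece, the *splice*, joins two helices with the same direction, say $(1,1,1)$. Leave the first after a letter $3$ and enter the second before a letter $1$. In between use the blocks $123,\ 12323,\ 13123,\ 12123$. Their displacements are $(1,1,1)$ and $2(1,1,1)-e_k$, so any offset can be bridged. All steps of a splice are positive and consecutive letters differ, which gives (D1) and (D2).

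**Assembly.** Draw the network in $\mathbb R^3$ with disjoint simple polygonal arcs whose sides have directions $(\pm1,\pm1,\pm1)$, beginning and ending as the table requires. This is possible because these directions span $\mathbb R^3$, polygonal arcs do not disconnect $\mathbb R^3$, and the half-lines at each node are distinct.

Dilate by a large factor. Place the pieces at the lattice points nearest to the nodes and to the turning points of the arcs. Where two signs change, use two bends a large fixed distance apart. Put a splice in the middle of each side. The offsets stay bounded under dilation, so the splices have bounded size. The result satisfies (D1) and (D2).

**The function.** Surround each piece by a ball. Call a corner *inner* if its middle vertex lies in one of these balls, and *outer* otherwise. We take the balls far apart, and so large that within distance $10$ of an outer corner the drawing is a single helix.

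For a lattice function $b$, the difference of the two sides of (D4), which we call the *slack*, is
$$b(u-s-t)-2b(u-s)+2b(u+t)-b(u+t+s).\tag{1}$$
Start with $(|z|^2-\epsilon^2z_1^2)/2$, where $\epsilon>0$ is small and rational, and make three changes.

*First change.* In coordinates centred at a piece, let $\ell$ be the sum of two coordinates, signed so that both are nondecreasing along the piece. Let $z_m$ be the remaining coordinate. On the ball enlarged by $3$, add
$$\epsilon\,(-\ell^3/6-\ell z_m^2/2).$$
All three second differences of this polynomial equal $-\epsilon\ell$. So each inner corner now has slack $\epsilon\,\ell(t+s)+O(\epsilon^2)>0$. Outer corners have slack $O(\epsilon)$.

*Second change.* Subtract $1/3$ on the set of anchor points of the outer corners and of the corners ending at an AND vertex.

No lowered point is a vertex, or has the form $u-s-t$ for a corner. Indeed, on the helix $(123)^\infty$ the anchor points are congruent to $(0,1,0)$ or $(1,0,1)$ modulo $2$. The vertices, and the points $u-s-t\equiv u+t+s$, lie in the other six classes. By symmetry this settles outer corners and the incoming helix of an AND piece. On the outgoing branches of that piece, the vertices and the points $u-s-t$ have $z_2\ge-1$, whereas the lowered point is $(0,-2,-1)$.

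By (1), no slack decreases, and the selected corners gain at least $2/3$. All second differences are still at least $1/3-O(\epsilon)$.

*Third change.* Add $(1-\epsilon^2)/2$ at each AND vertex. There we now have $\Delta_1=0$ and $\Delta_2=\Delta_3=\epsilon^2$. No other second difference decreases. An AND vertex is not an anchor point, so only the corner ending there loses slack, and it loses less than $1/2$.

For small $\epsilon$, (D3) and (D4) follow. ∎

For each outgoing step $s$ at a non-AND vertex $v$, choose a small $\eta>0$, which may depend on $(v,s)$. Call $Y=v-\eta s$ a *leaf* and $[Y,v+s]$ a *rod of $v$*. The rod of an AND vertex is $[v-e_1,v+e_1]$. The sink also counts as a leaf. Let $K$ be the set of leaves.

The two ends $X$ of a rod of $v$ have *weights* $m_X>0$, defined by $\sum m_X=1$ and $\sum m_XX=v$.

We say that $g$ has a *$k$-kink* at $z^0$ if $g-c|z_k-z^0_k|$ is separately convex near $z^0$ for some $c>0$.

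**Lemma 3.** *There is $\eta_0>0$ such that, whenever all $\eta\le\eta_0$, some separately convex $g:\mathbb R^3\to\mathbb R$ has the following properties.*

1. *$g$ is affine on each rod.*
2. *$g$ has all three kinks at each leaf. At each end of a rod it has a kink in the direction of that rod.*
3. *At an interior point of a rod, other than an OR vertex, $g$ has kinks in both transverse directions.*
4. *Near an OR vertex $v$, the function $g-c(|z_1-v_1||z_2-v_2|+|z_3-v_3|)$ is separately convex for some $c>0$.*

*If the numbers $\eta$ are rational, then $g$ is rational at rational points.*

*Proof.* Put $\Lambda(t)=(1-|t|)_+$ and $g_0(z)=\sum_u\hat g(u)\prod_k\Lambda(z_k-u_k)$. Then
$$\partial_i^2g_0=\sum_u\Delta_i\hat g(u)\,\mu_{u,i},\qquad \mu_{u,i}=\delta(z_i-u_i)\prod_{l\ne i}\Lambda(z_l-u_l).$$
Consider a step $s=\pm e_k$ at a non-AND vertex $v$. By (D1), $v-s$ is not a vertex. Put $H=\Delta_k\hat g(v)$, $\eta'=\eta/(1-\eta)$ and $\phi(t)=\min\{t,\eta'(1-t)\}_+$. Subtract from $g_0$ the function
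$$H\,\phi\big((v-z)\cdot s\big)\prod_{l\ne k}\Lambda(z_l-v_l).\tag{2}$$
Let $g$ be the result of doing this for all such steps. We track the effect of (2) on second derivatives.

*In direction $k$*, the subtraction cancels the term $H\mu_{v,k}$. It subtracts $H\eta'\mu_{v-s,k}$, and it adds a nonnegative measure with positive density at the leaf.

*In a direction $i\neq k$*, it creates negative terms only on the planes through $u=v\pm e_i$. We have $\phi(t)\le\eta'\Lambda(t)$ and $\phi(t)\le\Lambda(t-1)$. So the size of such a term is bounded both by $H\eta'\mu_{u,i}$ and by $H\mu_{u-s,i}$.

If $u$ is not $i$-open, use the first bound. If $u$ is $i$-open, use the second. In that case (D1) shows that $u\to v\to v+s$ is a corner with anchor $(u-s,i)$, and that $u-s$ is not $i$-open.

By (D2)–(D4), for small $\eta_0$ we obtain
$$\partial_i^2g\ \ge\sum_{u\text{ not }i\text{-open}}c_{u,i}\,\mu_{u,i}\ +\ (\text{the leaf terms}),\qquad c_{u,i}>0.$$
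Hence $g$ is separately convex. No unit lattice segment has two $i$-open ends, so properties 2 and 3 follow. For property 4, note that the terms $\mu_{v\pm e_2,1}$ and $\mu_{v\pm e_1,2}$ give densities at least $c|z_2-v_2|$ and $c|z_1-v_1|$ near $v$, and that $v$ is not $3$-open.

Finally, (2) vanishes on every lattice line except the one containing its rod. There it is supported on $[v-s,v]$ and removes the kink at $v$. At an AND vertex there is no kink to remove. This proves property 1. ∎

## 5. A dynamic programming inequality for all microstructures

Identify $(z,E)\in\mathbb R^3\times\mathbb R^n$ with the $4\times n$ matrix with rows $z_1e_1,z_2e_2,z_3e_3,E$. Let $\mathcal Y$ be the set of homogeneous gradient Young measures supported in $K\times\mathbb R^n$. Write $z(\nu)=\int z\,d\nu$, and put
$$\mathcal Y_0=\Big\{\nu\in\mathcal Y:\int g(z)\,d\nu=g(z(\nu))\Big\}.$$
Let $W$ be continuous on $K\times\mathbb R^n$, with $c|E|^2-C\le W\le C(1+|E|^2)$ and $c>0$. For $J\in\mathbb R^n$ define
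$$U(z,J)=\inf\Big\{\int(W-2J\cdot E)\,d\nu:\ \nu\in\mathcal Y_0,\ z(\nu)=z\Big\}\in(-\infty,\infty].$$

**Proposition 4.**

**(i)** *Every $\nu\in\mathcal Y$ satisfies $\int g\,d\nu\ge g(z(\nu))$.*

**(ii)** *At a leaf $Y$, we have $U(Y,J)\ge\min_E[W(Y,E)-2J\cdot E]$.*

**(iii)** *Let $v$ be a vertex other than the sink. For each rod of $v$, with direction $e_k$, choose vectors $J_X$ at its ends such that $\sum m_XJ_X=J$ and $(J_X-J)\cdot e_k=0$. Then*
$$U(v,J)\ge\min_{\text{rods of }v}\ \sum_Xm_XU(X,J_X).$$

*Proof.* **Step 1: a stopped martingale.** Let $\nu\in\mathcal Y$ and $z^*=z(\nu)$. Take a generating sequence $F_h$ as in (F3). Let $(z_h,E_h)$ be a nearest point to $F_h$ in $K\times\mathbb R^n$, and let $d_h$ be the distance. Then $d_h\to0$ in $L^2$. Since $F_h$ is a gradient,
$$\sum_{\xi\ne0}\frac{\xi_m^2}{|\xi|^2}\,|\hat z_{h,k}(\xi)|^2\to0\qquad(m\ne k).\tag{3}$$
With $P_t=e^{t\Delta/2}$, the sum in (3) equals $\int_0^\infty\|\partial_mP_tz_{h,k}\|_2^2\,dt$.

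Let $B_t$ be Brownian motion on $\mathbb T^n$ with uniform initial law. Consider the bounded continuous martingale
$$M_t=(P_{T-t}z_h)(B_t),\qquad 0\le t\le T.$$
Choose $T=T_h$ so large that $M_0\to z^*$ uniformly. For $k\ne l$,
$$\mathbb E\int_0^T|d\langle M^k,M^l\rangle|\le\sum_m\int_0^\infty\|\partial_mP_tz_{h,k}\|_2\,\|\partial_mP_tz_{h,l}\|_2\,dt\to0,\tag{4}$$
by (3) and Cauchy–Schwarz, because each $m$ differs from $k$ or from $l$.

Let $\mathcal C$ be a closed cube centred at $z^*$. Let $\tau$ be the minimum of $T$ and the first time $M$ hits $\partial\mathcal C$. Along a subsequence, $M_\tau$ converges in law to a random point $\zeta$ with mean $z^*$. In Itô's formula for a smooth separately convex function, the diagonal terms are nonnegative and the mixed terms vanish in the limit by (4). After mollification this gives
$$\mathbb E\,\varphi(\zeta)\ge\varphi(z^*)\quad\text{for every }\varphi\text{ that is separately convex near }\mathcal C.\tag{5}$$
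For a large cube we have $\tau=T$, and (i) follows.

**Step 2: the equality case.** Now let $\nu\in\mathcal Y_0$, and let $f$ satisfy the same conditions as $W$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. To a gradient field on $\mathbb R^n$, with $z,E,d$ defined as above, associate the tuple
$$\Big(\int z\,d\gamma,\ \int g(z)\,d\gamma,\ \int f(z,E)\,d\gamma,\ \int d^2\,d\gamma\Big).$$
Apply this to the random field $x\mapsto F_h(B_\tau+\sqrt{T-\tau}\,x)$. By the strong Markov property, the entries are the conditional expectations, at time $\tau$, of the corresponding quantities at $B_T$. The first entry is $M_\tau$.

The tuples are bounded in $L^1$. Along a subsequence they converge in law to $(\zeta,\Gamma,\Phi,0)$, where
$$\mathbb E\,\Gamma=g(z^*),\qquad \mathbb E\,\Phi\le\int f\,d\nu.\tag{6}$$

Almost every value of the limit tuple is a limit of tuples of gradient fields. Those fields are bounded in $L^2(\gamma)$, because $f$ is coercive. By (F4), a subsequence generates measures $\nu_x\in\mathcal Y$. With $b(x)=z(\nu_x)$, we have
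$$\zeta=\int b\,d\gamma,\qquad\Gamma=\iint g\,d\nu_x\,d\gamma,\qquad\Phi\ge\iint f\,d\nu_x\,d\gamma.$$
Each $b_ke_k$ is a gradient, so $b_k$ depends only on $x_k$. Thus $b_1,b_2,b_3$ are independent under $\gamma$. By (i) and Jensen's inequality, for each $i$,
$$\Gamma\ge\int g(b)\,d\gamma\ge\int g\big(\zeta+(b_i-\zeta_i)e_i\big)\,d\gamma\ge g(\zeta).\tag{7}$$
Comparing with (5) and (6), we find that $\mathbb E g(\zeta)=g(z^*)$ and that almost surely equality holds throughout (7). In particular $\nu_x\in\mathcal Y_0$ for almost every $x$.

Applying (5) once more gives:
$$\text{if }\psi\ge0,\ \psi(z^*)=0\text{ and }g-\psi\text{ is separately convex near }\mathcal C,\text{ then }\psi(\zeta)=0\text{ a.s.}\tag{8}$$

If $z^*$ is a leaf and $\mathcal C$ is small, the three kinks and (8) give $\zeta=z^*$. Then $\mathbb P(\tau<T)\to0$, so $z_h\to z^*$ in measure. This proves (ii).

**Step 3: confinement to the rods.** Let $S$ be the union of the rods of $v$, and suppose $z^*\in S$ is not an end of one of them. Choose $\mathcal C$ so small that Lemma 3 applies in it, that it contains no leaf, and that it contains no vertex except possibly $z^*$. Then $\tau<T$. By (8) and properties 3 and 4, we have $\zeta\in S\cap\partial\mathcal C$ almost surely.

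So $\zeta$ is an interior point of a rod, of direction $e_k$ say, and $g$ has both transverse kinks there. Equality in (7) forces $b_i=\zeta_i$ for $i\neq k$. The kinks at the ends of the rod then force $b$ to take values in that rod. Hence $b(x)\in S$ almost everywhere.

**Step 4: a minimum principle.** The prescribed vectors extend to an affine map $J(z)$ with $J(v)=J$, $J(X)=J_X$ and $\partial J_k/\partial z_k=0$ for $k\le3$. Let $\ell$ be any affine function with $\ell(X)\le U(X,J_X)$ at all ends $X$. Put
$$f(z,E)=W(z,E)-2J(z)\cdot E-\ell(z),\qquad u(z)=U(z,J(z))-\ell(z).$$
For $m\ne k$, the product $z_kE_m$ is a $2\times2$ minor. So (F3) gives
$$u(z)=\inf\Big\{\int f\,d\nu:\nu\in\mathcal Y_0,\ z(\nu)=z\Big\}.$$
By coercivity and (F3), $u$ is lower semicontinuous and the infimum is attained when finite. Also $u\ge0$ at the ends.

Suppose $u(v)<0$. For small $\epsilon>0$, the function $u-\epsilon|z|^2$ attains its minimum over $S$ at a point $z^*$ that is not an end. Apply Steps 2 and 3 to a minimizing $\nu$ at $z^*$:
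$$u(z^*)\ge\mathbb E\,\Phi\ge\mathbb E\int u(b)\,d\gamma\ge u(z^*)+\epsilon\,\mathbb E|\zeta-z^*|^2.$$
This is impossible, since $\zeta\in\partial\mathcal C$. Therefore $U(v,J)\ge\ell(v)$.

The rods of $v$ have independent directions. So the supremum of $\ell(v)$ over all admissible $\ell$ is the right-hand side of (iii). ∎

## 6. The phases

Take a large even integer $m_0$ and put $\kappa_k^0=(m_0+k-2)/(2m_0)$ for $k=1,2,3$. Define rationals $a_1^0,a_2^0,a_3^0$, close to $1$, by $\sum_{i\ne k}1/a_i^0=1/\kappa_k^0$. Set
$$p=\kappa_1^0/\kappa_2^0,\qquad q=\kappa_2^0/\kappa_3^0.$$
These are multiplicatively independent, since $m_0-1,m_0,m_0+1$ are pairwise coprime. Fix the network, its drawing and $\eta_0$.

For small $\rho>0$, put $a_i(z)=a_i^0+\rho z_i$, $w=(1,1,1)$ and
$$D(z)=\operatorname{diag}(a_1,a_2,a_3),\qquad R(z,r)=D(z)+r\,w\otimes w.$$
On a rod of direction $e_k$, the number $\kappa=(\sum_{i\ne k}1/a_i)^{-1}$ is constant. It does not depend on $\eta$.

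**Lemma 5.** *One can choose an arbitrarily small rational $\rho$, rational numbers $\eta\le\eta_0$, rational $\beta_v>0$ at the vertices, and $\beta_Y\in\{0,\infty\}$ at the leaves other than the sink, so that the following hold.*

1. *On every rod of a vertex $v$,*
$$\frac1{\kappa+\beta_v}=\sum_X\frac{m_X}{\kappa+\beta_X}.\tag{9}$$
2. *The product of $(\kappa+\beta_u)/(\kappa+\beta_{u'})$ over the steps $u\to u'$ of a wire equals its label.*
3. *Every wire has an interior vertex with $\beta>1$, which we call large.*

*Proof.* Give a helix vertex with incoming axis $i$ and outgoing axis $k$ the ratio $\kappa_i^0/\kappa_k^0$. The three ratios on a helix are $p,q,(pq)^{-1}$ or their inverses. On each wire select pairwise nonadjacent helix vertices whose ratios multiply to the label, using each of the three ratios at least once. These will be the large vertices. Call all others small.

The small vertices span a forest. We can therefore assign them values $\beta_v=\omega^{d(v)}$, where the positive integer $d$ is unchanged along steps leaving an AND vertex and strictly decreases along all other steps between small vertices.

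As $\rho,\omega\to0$, the product in property 2 tends to the label times
$$\prod_{\text{large }v}\frac{\kappa_k^0+\beta_v}{\kappa_i^0+\beta_v}.$$
Some of these factors exceed $1$, some are less than $1$, and each tends to $1$ as $\beta_v\to\infty$. So there are arbitrarily large values $\beta_v$ that make this product equal to $1$.

The exact product is a nonconstant Möbius function of any one large $\beta_v$. Take $\rho,\omega$ small and rational, and move all but one of the large values on each wire to nearby rationals. The equation for the remaining value then has a nearby rational solution. This gives property 2.

At AND vertices (9) holds because the three values of $\beta$ agree. For any other step $v\to v'$, set
$$\beta_Y=\infty,\quad m_{v'}=\frac{\kappa+\beta_{v'}}{\kappa+\beta_v}\quad(v\text{ large}),\qquad\quad \beta_Y=0,\quad m_{v'}=\frac{\beta_v(\kappa+\beta_{v'})}{\beta_{v'}(\kappa+\beta_v)}\quad(v\text{ small}).$$
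Then (9) holds. These weights are as small as we please, so $\eta=m_{v'}/(1-m_{v'})\le\eta_0$. ∎

A *state* $y\ge0$ at $v$ determines states at the ends of each of its rods:
$$y_X=\frac{V}{\kappa+\beta_X},\qquad V=(\kappa+\beta_v)y.\tag{10}$$
Here $y_X=0$ if $\beta_X=\infty$. By (9), $\sum m_Xy_X=y$. Along a wire the state is multiplied by the label.

Fix a small rational $L\in(0,1)$. We represent the argument $\lambda$ at a node by the state $y_0\lambda$. Here $y_0\in(0,L)$ is rational and so small that $V\le L$ along every wire whose initial argument is at most $1$.

Each phase $j$ has a position $z_j\in K$, a number $r_j$ and a *price* $c_j$:

- a leaf with $\beta_Y=0$ carries one phase, with $(r,c)=(0,0)$;
- a leaf with $\beta_Y=\infty$ carries two phases, with $(r,c)=(0,0)$ and $(L,L)$;
- the sink, with its value $\beta<1$, carries one phase, with $(r,c)=\big(\beta y_0/(1+y_0),\ \beta y_0\big)$.

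In all cases $0\le r_j\le c_j\le L$. The conductivities are
$$\sigma_j=R(z_j,r_j)^{-1}\oplus A_j,$$
where the $A_j$ are positive definite blocks of size $n-3$, chosen in Section 8. The first blocks are rational and as close to $I$ as we please.

For $\lambda>0$ and $y=y_0\lambda$, put
$$R_\lambda=R\Big(o,\frac{\beta_oy}{1+y}\Big),\qquad c_\lambda=\beta_oy.$$
With $g$ from Lemma 3, consider the linear conditions
$$\sum\theta_jz_j=o,\qquad\sum\theta_jg(z_j)=g(o),\qquad\sum\theta_jc_j\le c_\lambda.\tag{11}$$

## 7. Derivations and composites

**Proposition 6.** *A derivation of $\mathrm{Root}(\lambda)$ with all arguments at most $1$ gives a vector $\theta$ that satisfies (11) with equality and for which $(\theta,R_\lambda^{-1}\oplus\sum\theta_jA_j)\in\mathbf G$.*

*Proof.* Laminate the resistivities $R(X,r_X)$ at the ends of a rod, with proportions $m_X$ and normal $e_k$. The current component $J_k$ and the field components $E_i=a_iJ_i+r\,w\cdot J$, $i\ne k$, agree in the two layers. Hence so does
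$$(1+r/\kappa)\,w\cdot J=J_k+\sum_{i\neq k}E_i/a_i.$$
Averaging $E=DJ+r(w\cdot J)w$ now shows that the effective resistivity is $R(v,r)$, where
$$\frac1{\kappa+r}=\sum_X\frac{m_X}{\kappa+r_X}.\tag{12}$$
The additional blocks are averaged arithmetically.

To a point $X$ with state $y_X$ and $\beta_X<\infty$, assign
$$r_X=\frac{\beta_Xy_X}{1+y_X},\qquad c_X=\beta_Xy_X.$$
If $\beta_X=\infty$, assign $r_X=c_X=V$. In every case (10) gives
$$\frac1{\kappa+r_X}=\frac{1+y_X}{\kappa+V},\qquad c_X=V-\kappa y_X.$$
Both expressions are affine in $y_X$, and they also hold at $v$. By (12), laminating the materials assigned to the ends produces the material and the price assigned to $v$.

The materials assigned to the leaves are available. If $\beta_Y=0$, the material is a phase. If $\beta_Y=\infty$, laminate the two phases with normal $w$ and fraction $V/L$ of the second; this averages $r$ arithmetically. The sink is reached only with state $y_0$, which gives its phase.

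The derivation thus defines a possibly infinite tree of laminations. Along each wire a definite fraction of the volume goes to leaves. So the volume not yet assigned to leaves tends to zero with the depth, and this defines $\theta$. Truncate the tree, replace the unassigned part by any phase, and pass to the limit using (F2). Equality holds in (11) because $z$, $g$ and the price are averaged at every lamination. ∎

**Proposition 7.** *If $(\theta,R_\lambda^{-1}\oplus A)\in\mathbf G$ for some $A$, and (11) holds, then $\mathrm{Root}(\lambda)$ is derivable.*

*Proof.* Apply Section 5 with
$$W(z,E)=\min_{j:\,z_j=z}(E\cdot\sigma_jE+c_j).$$
We use currents $J\in\mathbb R^3\subset\mathbb R^n$ with state $y=w\cdot J-1\ge0$. At vertices and leaves define the *excess*
$$e(X,J)=U(X,J)+J\cdot D(X)J+\beta_Xy^2.$$
When $\beta_X=\infty$ we use only $y=0$, and the last term is zero.

**Step 1: bounds.** For $z\in K$,
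$$\min_E[W(z,E)-2J\cdot E]=-J\cdot D(z)J-\max_{j:\,z_j=z}\big[r_j(1+y)^2-c_j\big].$$
By Proposition 4(ii), $e\ge0$ at the leaves. At the sink this computation gives
$$e\ge\frac{\beta\,(y-y_0)^2}{1+y_0}.\tag{13}$$
Since $D$ is affine and $r_j\le c_j\le L$, at every vertex we also have
$$e(v,J)\ge\beta_vy^2-L(2y+y^2).\tag{14}$$

**Step 2: propagation.** On a rod of $v$ with direction $e_k$, put
$$J_X=J+(y_X-y)\,\kappa\sum_{i\ne k}e_i/a_i.$$
These vectors are admissible in Proposition 4(iii), and $J_X$ has state $y_X$. By (9) and (10),
$$\sum_X m_X\big[J_X\cdot D(X)J_X+\beta_Xy_X^2\big]=J\cdot D(v)J+\sum_X\frac{m_XV^2}{\kappa+\beta_X}-\kappa y^2=J\cdot D(v)J+\beta_vy^2.$$
Therefore
$$e(v,J)\ge\min_{\text{rods of }v}\sum_Xm_X\,e(X,J_X).\tag{15}$$

Let $e_*$ be the infimum of $e$ over the large vertices and all our currents. By (14), $e_*>-\infty$. From any vertex, finitely many applications of (15) lead to leaves and large vertices. When we start at a large vertex, the total weight reaching the next large vertices is at most some fixed $\bar m<1$. Thus $e_*\ge\bar m\min(e_*,0)$. This gives $e_*\ge0$, and hence $e\ge0$ everywhere.

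**Step 3: the excess at the root vanishes.** Take periodic composites $\chi_h$ whose fractions and effective tensors $\sigma_h^*$ converge to the given pair. Let $z_h(x)$ be the position of the phase $\chi_h(x)$.

Let $J^0=e_k-e_l$, with $k,l\le3$ distinct, and let $J_h$ be the actual current with mean $J^0$. Then
$$\int(J^0-J_h)\cdot\sigma_{\chi_h}^{-1}(J^0-J_h)=J^0\cdot\Big(\int\sigma_{\chi_h}^{-1}\Big)J^0-J^0\cdot(\sigma_h^*)^{-1}J^0.$$
Since $w\cdot J^0=0$, both terms on the right tend to $J^0\cdot D(o)J^0$, by (11). So
$$\sigma_{\chi_h}^{-1}J^0=a_k(z_h)e_k-a_l(z_h)e_l$$
is within $o(1)$ in $L^2$ of the gradient $\sigma_{\chi_h}^{-1}J_h$.

Given $m\ne k$, choose $l\le 3$ different from $k$ and $m$. Comparing the Fourier coefficients of components $k$ and $m$ gives (3). Equivalently, each field $z_{h,k}e_k$ is within $o(1)$ of a periodic gradient field.

Now take $J$ with state $y=y_0\lambda$, and let $E_h$ be the actual electric field with mean $R_\lambda J$. A subsequence of $(z_h,E_h)$ generates some $\nu\in\mathcal Y$. By (11), $z(\nu)=o$ and $\nu\in\mathcal Y_0$. Consequently
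$$U(o,J)\le-J\cdot R_\lambda J+c_\lambda=-J\cdot D(o)J-\beta_oy^2.$$
So $e(o,J)=0$.

**Step 4: the derivation.** If $e(v,J)=0$, then by (15) some rod of $v$ has zero excess at both ends. Follow such rods from the root. This produces a tree that obeys the rules of the network.

By (13), the sink is reached only with argument $1$. By (14), the state at a large vertex satisfies $y\le2L/(\beta_v-L)$. Every wire contains a large vertex, so all arguments are bounded. The tree is a derivation. ∎

## 8. Proof of the theorem

### Part (b)

Put
$$M_j=\begin{pmatrix}w\cdot z_j&g(z_j)\\ g(z_j)&c_j\end{pmatrix},\qquad M_\lambda=\begin{pmatrix}w\cdot o&g(o)\\ g(o)&c_\lambda\end{pmatrix}.$$
For a small rational $\epsilon>0$, let $A_j=(I_2-\epsilon M_j)\oplus I_{n-5}$. Define $A_\lambda$ in the same way from $M_\lambda$. We claim that, for $\lambda=p^m$,
$$R_\lambda^{-1}\oplus A_\lambda\in G\iff m\in\mathcal S.\tag{16}$$
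If $m\in\mathcal S$, apply Lemma 1 and Proposition 6.

Conversely, suppose the tensor is attained with fractions $\theta$. The first bound in (F1) gives
$$\sum\theta_jM_j\le M_\lambda,$$
so $\sum\theta_j\,w\cdot z_j\le w\cdot o$. The second bound, tested on $e_k-e_l$, gives
$$\sum\theta_j(e_k+e_l)\cdot z_j\ge(e_k+e_l)\cdot o$$
for each of the three pairs $k<l\le3$. Summing shows that all these scalar inequalities are equalities. Hence $\sum\theta_jz_j=o$.

The positive semidefinite matrix $M_\lambda-\sum\theta_jM_j$ therefore has zero upper left entry. Its off-diagonal entry must vanish, and its lower right entry is nonnegative. This is (11). Proposition 7 and Lemma 1 give $m\in\mathcal S$.

The tensor in (16) is rational and computable from $m$. An enumeration of the rational points of $G$ would thus enumerate $\mathcal S$, which is impossible.

### Part (a)

Take all $A_j=I$. By Lemma 1 and Propositions 6 and 7, $m\in\mathcal S$ holds exactly when
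$$\text{some }\theta\text{ satisfies (11) and }(\theta,R_\lambda^{-1}\oplus I)\in\mathbf G,\qquad\lambda=p^m.\tag{17}$$
The conditions (11) have rational coefficients. So it suffices to show that $\theta$ can be chosen rational when $m\in\mathcal S$. An enumeration of the rational points of $\mathbf G$ would then enumerate $\mathcal S$.

The construction in Proposition 6 assigns a fraction vector to a derivation from any node. When the arguments lie in $\mathcal X$, each finite part of the tree contributes a rational vector. Write $\equiv$ for congruence modulo $\mathbb Q^N$.

Call $(P,\lambda)$ *true* if $P$ is basic, $\lambda\in\mathcal X$, and $P(\lambda)$ is derivable. For each true pair, fix an alternative of its rule whose members $(P_i,\lambda_i)$ are true. Iterating these choices gives a derivation, with fraction vector $\theta(P,\lambda)$. The derivation for $\mathrm{Pos}$ is finite, so $\theta(\mathrm{Pos},\lambda)$ is rational. In general,
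$$\theta(P,\lambda)\equiv\sum_im_i\,\theta(P_i,\lambda_i),\qquad m_i\in\mathbb Q_{\ge0},\quad\sum_i m_i\le\bar m<1,$$
with $\bar m$ fixed.

Derive $\mathrm{Hub}(\lambda)$ by passing directly to $P(\lambda)$. Its fraction vector satisfies $\varphi(P,\lambda)\equiv m_P\,\theta(P,\lambda)$, where $m_P>0$ is rational and independent of $\lambda$. The vectors
$$F(P,\lambda)=\frac{\varphi(P,\lambda)-\varphi(\mathrm{Pos},\lambda)}{m_P}$$
are uniformly bounded and satisfy $F(P,\lambda)\equiv\theta(P,\lambda)$. Let $\mathcal D$ be their real span. Then
$$F(P,\lambda)-\sum_im_iF(P_i,\lambda_i)\in\mathcal D\cap\mathbb Q^N.$$
When this relation is iterated, the remainder tends to zero geometrically. So each $F(P,\lambda)$ lies in the real span of $\mathcal D\cap\mathbb Q^N$. Hence $\mathcal D$ has a rational basis.

For each $\lambda\in\mathcal X$, fix a finite sequence of hub moves within $\mathcal X$ from $p^m$ to $\lambda$. For a true pair $(P,\lambda)$, derive $\mathrm{Root}(p^m)$ as follows. On the first branch make these moves and then pass to $P(\lambda)$. On the second branch use the fixed derivation of $Q_0(p^m)$. The fraction vector has the form
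$$b_\lambda+m_{P,\lambda}F(P,\lambda),\qquad m_{P,\lambda}>0,$$
where $b_\lambda$ is the vector obtained for $P=\mathrm{Pos}$. Moreover $b_\lambda\equiv m'F(Q_0,p^m)$, with $m'$ independent of $\lambda$.

The affine hull of these fraction vectors has direction space $\mathcal D+\operatorname{span}\{b_\lambda-b_{\lambda'}\}$, which has a rational basis. It contains the rational point $b_\lambda-m'F(Q_0,p^m)$. So rational points are dense in the affine hull. The convex hull has nonempty relative interior, and therefore contains a rational point.

All these composites have the same effective tensor. Laminating them keeps that tensor and averages the fractions. Thus every point of the convex hull satisfies (17). This proves (a).

### Definability

Suppose $G$ in (b), or $\mathbf G$ in (a), were definable in an o-minimal expansion of the real field. Then the set of $\lambda\in(0,1]$ satisfying the left side of (16), respectively the condition in (17), would be a finite union of points and intervals. Since $p^m\to0$, the set $\mathcal S$ would be finite or cofinite, a contradiction. ∎

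The composites used in the positive direction are limits of finite-rank laminates. The theorem therefore also holds for the closure of the set of laminates, and for every set between that closure and the G-closure.

## References

1. G. Allaire, *Shape Optimization by the Homogenization Method*, Springer, 2002.
2. R. Bañuelos, P. Méndez-Hernández, Space-time Brownian motion and the Beurling–Ahlfors transform, *Indiana Univ. Math. J.* 52 (2003).
3. S. Basu, H. Amini Khorasgani, H. Maji, H. Nguyen, Solving polynomial inequalities over spaces of convex sets and applications, arXiv:2608.07794.
4. P. Bogdan, On fourteen problems in the theory of composites, arXiv:2611.29402.
5. P. Bouyer, T. Brihaye, N. Markey, Improved undecidability results on weighted timed automata, *Inform. Process. Lett.* 98 (2006).
6. A. Cherkaev, Bounds for effective properties of multimaterial two-dimensional conducting composites, *Mech. Mater.* 41 (2009).
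7. A. Cherkaev, L. Gibiansky, Optimal isotropic three-material conducting composites with an ideal conductor, in the plane and in space, arXiv:2611.29235.
8. L. van den Dries, C. Miller, On the real exponential field with restricted analytic functions, *Israel J. Math.* 85 (1994).
9. I. Fonseca, S. Müller, P. Pedregal, Analysis of concentration and oscillation effects generated by gradients, *SIAM J. Math. Anal.* 29 (1998).
10. G. Francfort, G. Milton, Sets of conductivity and elasticity tensors stable under lamination, *Comm. Pure Appl. Math.* 47 (1994).
11. Y. Grabovsky, The G-closure of two well-ordered, anisotropic conductors, *Proc. Roy. Soc. Edinburgh A* 123 (1993).
12. D. Kinderlehrer, P. Pedregal, Gradient Young measures generated by sequences in Sobolev spaces, *J. Geom. Anal.* 4 (1994).
13. J. Lee, P. F. X. Müller, S. Müller, Compensated compactness, separately convex functions and interpolatory estimates between Riesz transforms and Haar projections, *Comm. PDE* 36 (2011).
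14. B. Li, H. Lou, Cesari-type conditions for semilinear elliptic equations with leading term containing controls, arXiv preprint, December 2010.
15. K. Lurie, A. Cherkaev, Exact estimates of conductivity of composites formed by two isotropically conducting media taken in prescribed proportion, *Proc. Roy. Soc. Edinburgh A* 99 (1984).
16. J. Matoušek, P. Plecháč, On functional separately convex hulls, *Discrete Comput. Geom.* 19 (1998).
17. C. Meroni, B. Raiţă, Semialgebraic rank-one convex hulls: 2×2 triangular matrices and beyond, arXiv:2509.07541.
18. N. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, *Ann. Scuola Norm. Sup. Pisa* 17 (1963).
19. G. Milton, *The Theory of Composites*, Cambridge University Press, 2002.
20. M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.
21. S. Müller, Rank-one convexity implies quasiconvexity on diagonal matrices, *Int. Math. Res. Not.* (1999).
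22. V. Nesi, Bounds on the effective conductivity of two-dimensional composites made of $n\ge3$ isotropic phases in prescribed volume fraction, *Proc. Roy. Soc. Edinburgh A* 125 (1995).
23. U. Raitums, On the local representation of G-closure, *Arch. Ration. Mech. Anal.* 158 (2001).
24. V. Šverák, Rank-one convexity does not imply quasiconvexity, *Proc. Roy. Soc. Edinburgh A* 120 (1992).
25. L. Tartar, Estimations fines des coefficients homogénéisés, in *Ennio De Giorgi Colloquium*, Pitman, 1985.
26. L. Tartar, Some remarks on separately convex functions, in *Microstructure and Phase Transition*, Springer, 1993.
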